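# Sampling from the Quantum Sherrington–Kirkpatrick Model up to the Paramagnetic Instability

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that simulated quantum annealing, a classical Markov chain algorithm, samples the thermal state of the transverse-field Sherrington–Kirkpatrick model in polynomial time and to any inverse polynomial error in total variation, at every fixed temperature and every coupling below the predicted spin glass transition.

## 1 Introduction

The quantum Sherrington–Kirkpatrick (SK) model is the random Hamiltonian on $N$ qubits
$$H=-\frac{J}{\sqrt N}\sum_{i<j}W_{ij}Z_iZ_j-\Gamma\sum_iX_i .$$
Here $X_i,Z_i$ are Pauli matrices, and $W$ is symmetric with zero diagonal and independent standard Gaussian entries above the diagonal. It is the basic mean-field quantum spin glass and a standard benchmark for quantum annealing. We ask when a classical computer can sample from its Gibbs state at inverse temperature $\beta$.

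The usual method is path integral Monte Carlo. A *worldline* is a periodic path $s:[0,\beta)\to\{\pm1\}$ with finitely many jumps, viewed as a vector in $L^2[0,\beta)$. Let $\nu$ be the law of the worldline with a uniform initial sign whose jumps form a rate-$\Gamma$ Poisson process, conditioned to have an even number of points. Define
$$\mu_J(d\sigma)\propto e^{JU(\sigma)}\nu^{\otimes N}(d\sigma),\qquad U(\sigma)=\frac1{\sqrt N}\sum_{i<j}W_{ij}\langle\sigma_i,\sigma_j\rangle .$$
The Feynman–Kac formula [LRRS21, Appendix B] gives $\operatorname{Tr}e^{-\beta H}=(2\cosh\beta\Gamma)^N\nu^{\otimes N}(e^{JU})$. Under $\mu_J$, the slice $\sigma(0)\in\{\pm1\}^N$ has the law of a computational basis measurement of the Gibbs state.

A step of *worldline Glauber dynamics* resamples one uniformly chosen worldline given the others. *Simulated quantum annealing* [SMTC02] runs such a chain while the interaction is slowly strengthened relative to the transverse field. In our schedule it starts from $\nu^{\otimes N}$ and visits the couplings $J/N,2J/N,\dots,J$.

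One expects this algorithm to work throughout the paramagnetic phase, whose predicted extent is determined by a single worldline. For a symmetric kernel $K$ and a field $h$, write
$$\nu_{K,h}(ds)\propto e^{\frac12\langle s,Ks\rangle+\langle h,s\rangle}\nu(ds),$$
and let $\operatorname{Cov}_{K,h}$ be its covariance kernel. By the Griffiths inequalities, the kernels $G_0=0$, $G_{l+1}=\operatorname{Cov}_{J^2G_l,0}$ increase to the smallest nonnegative solution of
$$G=\operatorname{Cov}_{J^2G,0}.$$
This kernel is continuous and translation invariant. Its row sum $\chi(J)=\int_0^\beta G(0,\tau)\,d\tau$, the *local susceptibility*, is nondecreasing in $J$. Replica theory predicts that the paramagnet is stable exactly when $J\chi(J)<1$ [BM80, GL90, MH93], so we set
$$J_c(\beta,\Gamma)=\sup\{J:J\chi(J)<1\}.$$
We prove that the algorithm succeeds in all of this region.

**Theorem 1.1.** *Fix $\beta>0$, $\Gamma\ge0$, $0\le J<J_c(\beta,\Gamma)$ and $a>0$. There is a constant $b$ such that, for large $N$, the following hold with probability at least $1-N^{-a}$ over $W$.*

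1. *Simulated quantum annealing with $N^b$ updates at each coupling outputs a sample whose law is within total variation distance $N^{-a}$ of $\mu_J$.*
2. *Polynomially many runs estimate $\operatorname{Tr}e^{-\beta H}$ to relative error $N^{-a}$, with success probability at least $1-N^{-a}$.*

The best previous guarantee is due to Vuong [Vuo26], and for this model it requires $J<\Gamma/(4\tanh\beta\Gamma)$. For comparison, we check in Appendix A.3 that
$$\max\left\{\frac1\beta,\ \frac{\Gamma}{2\tanh\beta\Gamma}\right\}\le J_c\le\frac{\Gamma}{\tanh\beta\Gamma}.\tag{1.1}$$
At low temperature the earlier condition reads $\Gamma>4J$, while numerical work places the instability near $\Gamma\approx1.5J$ [You17]. At $\Gamma=0$ we have $J_c=1/\beta$, the critical point of the classical SK model. For $\Gamma>0$, the onset of glass order at $J_c$ is the physicists' prediction. We make no claim about $J\ge J_c$, or about $\beta$ growing with $N$.

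Theorem 1.1 follows from a functional inequality. Let $\mathcal E_\mu$ be the Dirichlet form of worldline Glauber dynamics, normalized as in Section 2.2. We say that $\mu$ satisfies a *$(\rho,\eta)$-weak Poincaré inequality* if
$$\operatorname{Var}_\mu(g)\le\rho\,\mathcal E_\mu(g)+\eta\qquad\text{whenever }|g|\le1 .$$

**Theorem 1.2.** *Fix $\bar J<J_c$ and $a>0$. There is $b$ such that, for large $N$ and each $J\in[0,\bar J]$, the measure $\mu_J$ satisfies an $(N^b,N^{-a})$-weak Poincaré inequality with probability at least $1-N^{-a}$.*

The proof needs one static input. It concerns the self-overlap $R(\sigma)=\frac1N\sum_i\sigma_i\otimes\sigma_i$, measured in the Hilbert–Schmidt norm.

**Proposition 1.3.** *Fix $\bar J<J_c$ and $\varepsilon>0$. There is $c>0$ such that $\mathbb E\,\mu_J(\|R(\sigma)-G\|>\varepsilon)\le e^{-cN}$ for large $N$ and all $J\in[0,\bar J]$.*

### 1.1 Technical overview

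We first replace $\mu_J$ by the posterior of a planted model whose prior is $\nu_{J^2G,0}$. The two measures differ by a factor $\exp(\frac{NJ^2}4\|R(\sigma)-G\|^2)$. Proposition 1.3 lets us treat this factor as polynomially bounded, which a weak Poincaré inequality can tolerate.

In the planted model we reveal worldlines one at a time. Let $D_k(T)$ be the expected variance of a worldline that survives time $T$ of the dynamics, after $k$ others have been revealed. Our central estimate is
$$D_k(\Lambda T)\le\big(J^2\chi^2+\varepsilon\big)D_{k+1}(T)+O(1/T),$$
where $\Lambda$ is a constant. There is no additive error of order $1/N$. Hence $O(\log N)$ iterations make $D_k(T)$ smaller than any given power of $1/N$, while $T$ stays polynomial.

To prove the estimate, remove a worldline $s$, run the dynamics of the remaining system for a time of order $T$, and observe the final state. Two inequalities then control what this observation says about $s$.

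1. The observation is produced without the row of $W$ attached to $s$. The Gaussian log-Sobolev inequality in that row bounds the information by about $\frac12J^2\chi D_{k+1}(T)$.
2. The marginal of $s$ is close to a ferromagnet in an external field. The Ding–Song–Sun inequality makes it $\chi$-sub-Gaussian, so information $I$ explains variance at most $2\chi I$.

It remains to compare the dynamics with and without $s$. We define the observation by the square root of a resolvent, so that this comparison changes $T$ by only a constant factor.

Proposition 1.3 does not follow from an annealed computation, because at low temperature the annealed partition function is dominated by nearly frozen worldlines. We instead use the Parisi formula, after coarse-graining imaginary time, and show that every critical point in the self-overlap lies near $G$.

### 1.2 Related work

**Simulating transverse-field Ising models.** Efficient classical algorithms are known for ferromagnets [Bra15], in one dimension [CH18], and under a Dobrushin condition [CS20]. Vuong [Vuo26] treats any interaction matrix whose spectral width is at most $\Gamma/\tanh\beta\Gamma$, and proves NP-hardness for worst-case matrices beyond that bound. Her result also allows $\beta$ to grow. For other quantum mean-field models, see [SZ26] on local observables of the SYK model and [NA26] on quantum $p$-spin models.

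**The classical SK model.** At $\Gamma=0$ and $\beta J<1$, total variation samplers were obtained in [LSS26, HLY26, DHMR26]. The last two analyze simulated annealing through weak Poincaré inequalities. A spectral gap is proved in [Ope26], and external fields are treated in [Li26]. Our exponent $b$ is not competitive with the running times known in this special case.

**Statics of the quantum SK model.** The free energy is annealed for $\beta J<1$ [LRRS21], and is given by a Parisi formula in general [MW24]. Glass order occurs at low temperature and weak field [LMRW21]. Manai and Warzel prove overlap concentration when $\Gamma>4J\tanh\beta\Gamma$ [MW26b], and locate the transition of a modified model with a self-overlap correction [MW26a]. These results do not cover the range needed in Proposition 1.3, so we include a proof.

**Our techniques.** The passage from weak Poincaré inequalities to annealing is from [HMRW25]. As in [DHMR26], we leave the planted model using a lower tail bound for the partition function. We prove that bound by Talagrand's convexity argument [Tal11]. Revealing spins one at a time is a standard localization scheme [CE22].

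The link between relaxation and reconstruction goes back at least to [MS06]. It has recently produced samplers up to the reconstruction threshold in sparse models, for example in [WYYZ26]. Our recursion has the same flavor.

The Ding–Song–Sun inequality [DSS23] was used for functional inequalities in [BD24] and for free worldlines in [MW26b]. We apply it with the self-consistent interaction present. Our overlap bound uses quadratic replica coupling, due to Guerra–Toninelli [GT02] and Latała; see [EKJ20] for overlap concentration in planted models.

**Organization.** Section 2 reduces the main theorems to a weak Poincaré inequality for the planted model. Section 3 proves the recursion, and Section 4 derives that inequality from it. Section 5 proves Proposition 1.3. Appendix A contains the remaining estimates.

### 1.3 Future directions

**Ground states.** Our constants deteriorate as $\beta$ grows. Does simulated quantum annealing sample the ground state in polynomial time up to the quantum critical point?

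**Worst-case starts.** Does worldline Glauber dynamics have a spectral gap for all $J<J_c$?

## 2 Preliminaries

### 2.1 Notation

- We fix $\beta,\Gamma$ and $\bar J<J_c$, and write $\chi=\chi(J)$. Constants $C,c>0$ may change from line to line. Outside Section 5 they are uniform over $J\in[0,\bar J]$. We always take $N$ large.
- A quantity is *negligible*, written $\mathrm{negl}$, if it is $O(N^{-a})$ for every $a$. An event holds *with overwhelming probability* if its complement has negligible probability.
- We write $|\cdot|$ for the norm of a vector, so worldlines have $|s|^2=\beta$. Kernels are identified with operators, and $\|\cdot\|$ is the Hilbert–Schmidt norm. The order $\le$ on kernels is pointwise, and $\preceq$ is the semidefinite order.
- For configurations of $n$ worldlines, $R(\sigma,\sigma')=\frac1N\sum_i\sigma_i\otimes\sigma'_i$. Thus
$$\sum_{i<j}\langle\sigma_i,\sigma_j\rangle\langle\sigma_i',\sigma_j'\rangle=\tfrac12\left(N^2\|R(\sigma,\sigma')\|^2-n\beta^2\right).\tag{2.1}$$

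### 2.2 Simulated quantum annealing

For a finite measure $\mu$ on configurations, let $E_l$ be conditional expectation given all worldlines except the $l$th. Put
$$\mathcal L_\mu=\sum_l(1-E_l),\qquad \mathcal E_\mu(g)=\sum_l\mu(|g-E_lg|^2).$$
The $l$th summand is the infimum of $\mu(|g-g'|^2)$ over functions $g'$ that do not depend on $\sigma_l$. Hence $\mathcal E_\mu$ is monotone, concave and homogeneous in $\mu$.

One Glauber update is the operator $1-\mathcal L_\mu/N$. It samples one worldline in a piecewise constant field. This can be done exactly, in real arithmetic, in time polynomial in $N$ and the number of jumps [KRSZ08].

*Proof of Theorem 1.1 from Theorem 1.2.* With probability $1-e^{-cN}$ we have $\|W\|_{\rm op}\le3\sqrt N$, and hence $|U|\le2\beta N$. Consecutive measures in the schedule then have relative density $f\le C$. Each of them has $O(N)$ jumps except with exponentially small probability.

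By the spectral theorem, $f_t=(1-\mathcal L/N)^tf$ satisfies $\mathcal E(f_t)\le CN/t$. Also $0\le f_t\le C$. A $(\rho,\eta)$-weak Poincaré inequality therefore bounds the total variation error of one stage, started exactly, by $C\sqrt{\rho N/t+\eta}$. These errors add over the $N$ stages. Theorem 1.2 with a larger $a$, together with a union bound, gives part 1.

For part 2, write $\nu^{\otimes N}(e^{JU})=\prod_{k=0}^{N-1}\mu_{kJ/N}(e^{JU/N})$. Each factor is the mean of a variable in $[1/C,C]$, and can be estimated by sampling. ∎

### 2.3 A single worldline

Call a law $p$ *$v$-sub-Gaussian* if $\log p(e^{\langle t,s-p(s)\rangle})\le v|t|^2/2$ for all $t$.

**Lemma 2.1.** *Let $0\le K,K'\le\bar K$ be bounded symmetric kernels, and let $\bar\chi$ be the largest row sum of $\operatorname{Cov}_{\bar K,0}$.*

*(a) For every $h$, we have $0\le\operatorname{Cov}_{K,h}\le\operatorname{Cov}_{\bar K,0}$. Hence $\operatorname{Cov}_{K,h}\preceq\bar\chi$, and $\nu_{K,h}$ is $\bar\chi$-sub-Gaussian.*

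*(b) Under $\nu_{K,0}$, we have $\operatorname{Var}\langle s,As\rangle\le2\bar\chi^2\|A\|^2$ for every $A$.*

*(c) $\|\operatorname{Cov}_{K,0}-\operatorname{Cov}_{K',0}\|_\infty\le\bar\chi^2\|K-K'\|_\infty$.*

*Proof.* Under $\nu$, the values of $s$ on a finite grid form a ferromagnetic Ising ring. Replacing $s$ by its grid values in the exponent, and refining the grid, exhibits $\nu_{K,h}$ as a limit of finite ferromagnets.

For a finite ferromagnet in an arbitrary real field, the covariance of two spins is nonnegative by FKG. It is at most their zero-field correlation by [DSS23, Corollary 1.3]. That correlation increases with the couplings, by Griffiths. This gives the pointwise bound in (a). The Schur test gives the operator bound, which holds for all tilts and so implies sub-Gaussianity.

At zero field, write $s_i=s(\tau_i)$ and $c_{ij}=\operatorname{Cov}_{K,0}(\tau_i,\tau_j)$. The Griffiths and Lebowitz [Leb74] inequalities state that
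$$0\le\operatorname{Cov}(s_1s_2,s_3s_4)\le c_{13}c_{24}+c_{14}c_{23}.\tag{2.2}$$
Integrating against $|A(\tau_1,\tau_2)A(\tau_3,\tau_4)|$ gives (b). Differentiating along the segment from $K$ to $K'$ gives (c). ∎

Since $\bar J\chi(\bar J)<1$, part (c) shows that $G$ is Lipschitz in $J\in[0,\bar J]$ in the supremum norm.

### 2.4 The planted model

Let $\pi=\nu_{J^2G,0}$. It has mean zero and covariance $G$, and $\|G\|_{\rm op}=\chi$. The *planted model on $n$ sites* draws $\sigma^*\sim\pi^{\otimes n}$ and sets
$$W_{ij}=\frac J{\sqrt N}\langle\sigma_i^*,\sigma_j^*\rangle+W^0_{ij}\qquad(i<j),$$
where the $W^0_{ij}$ are independent standard Gaussians. Let $\mu_k^{\rm pl}$ be the law of $\sigma^*$ given $W$ and $\sigma_1^*,\dots,\sigma_k^*$. We call the first $k$ sites *pinned*.

For $n=N$, write $\mu^{\rm pl}=\mu_0^{\rm pl}$. The planted law of $W$ has density
$$\mathcal Z(W)=\int\exp\Big(JU(\sigma)-\frac{J^2}{2N}\sum_{i<j}\langle\sigma_i,\sigma_j\rangle^2\Big)\pi^{\otimes N}(d\sigma)$$
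with respect to the original law. Set
$$\Xi(\sigma)=\frac{NJ^2}4\|R(\sigma)-G\|^2,\qquad\Theta_*=\log\nu\big(e^{J^2\langle s,Gs\rangle/2}\big)-\frac{J^2}4\|G\|^2.$$
Completing the square with (2.1) gives
$$\mu_J\propto e^{\Xi}\mu^{\rm pl},\qquad\nu^{\otimes N}(e^{JU})=e^{N\Theta_*-J^2\beta^2/4}\,\mathcal Z\,\mu^{\rm pl}(e^\Xi).\tag{2.3}$$

Most of our work goes into the next statement.

**Theorem 2.2.** *For every $a$ there is $b$ such that $\mu^{\rm pl}$ satisfies an $(N^b,N^{-a})$-weak Poincaré inequality with planted probability at least $1-N^{-a}$.*

The following two lemmas are proved in Appendix A. Throughout, $k_0=\lceil N^{1/20}\rceil$.

**Lemma 2.3.** *Let $N\le n\le N+k_0$ and $0\le k\le n$. There is a deterministic kernel $Q$ with $0\le G-Q\le G$ such that independent samples $\sigma^1,\sigma^2$ from $\mu_k^{\rm pl}$ satisfy*
$$\Pr\big[\|R(\sigma^1,\sigma^2)-Q\|>N^{-1/10}\big]\le e^{-N^{1/3}}.$$
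*The probability includes the planted data. If $k=0$, then $Q=0$.*

**Lemma 2.4.** *Let $\mathcal G=\{\sigma:\|R(\sigma)-G\|\le\varepsilon_0\}$ for a sufficiently small constant $\varepsilon_0$.*

*(a) Under the original law, $\Pr[\log\mathcal Z\le-u]\le Ce^{-cu^2}$ for all $u\ge0$.*

*(b) For some $c_0>0$, we have $\pi^{\otimes N}(e^{(1+c_0)\Xi};\mathcal G)\le C$.*

*Proof of Theorem 1.2.* By Lemma 2.4(a), an event of planted probability $p$ has original probability at most $Np+\mathrm{negl}$. Also, the planted average of $\mu^{\rm pl}$ is $\pi^{\otimes N}$. So for any $a'\ge a+2$, the following hold with original probability $1-O(N^{-a-1})$:

- $\mu^{\rm pl}$ satisfies an $(N^{b'},N^{-a'})$-weak Poincaré inequality, by Theorem 2.2;
- $\mu^{\rm pl}(e^{(1+c_0)\Xi};\mathcal G)\le N^{a+2}$, by Lemma 2.4(b);
- $\mu_J(\mathcal G^c)\le e^{-cN}$, by Proposition 1.3.

The last two items give $1\le\mu^{\rm pl}(e^\Xi)\le2N^{a+2}$. Thus $\mu_J\le e^\Xi\mu^{\rm pl}$ and $\mathcal E_{\mu^{\rm pl}}\le2N^{a+2}\mathcal E_{\mu_J}$. For $|g|\le1$, splitting according to whether $e^\Xi\le t$ gives
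$$\operatorname{Var}_{\mu_J}(g)\le t\operatorname{Var}_{\mu^{\rm pl}}(g)+4t^{-c_0}N^{a+2}+4e^{-cN}.$$
Take $t=N^{(2a+3)/c_0}$, and then choose $a'$ with $tN^{-a'}\le N^{-a-1}$. ∎

## 3 A cavity recursion for the slow variance

For a probability measure $\mu$ and a centered function $f$ with values in a Hilbert space, define the *slow variance*
$$\operatorname{Var}^T_\mu(f)=\mu\big\langle f,(1+T\mathcal L_\mu)^{-1}f\big\rangle=\sup_g\big\{2\mu\langle f,g\rangle-\mu(|g|^2)-T\mathcal E_\mu(g)\big\}.\tag{3.1}$$
It is nonincreasing in $T$. We work in the planted model on $n=N+k_0$ sites. For $k_0\le k<n$, let
$$D_k(T)=\mathbb E\operatorname{Var}^T_{\mu_k^{\rm pl}}\big(\sigma_{k+1}-\mu_k^{\rm pl}(\sigma_{k+1})\big),\qquad D_k^*(T)=\mathbb E\sup_f\operatorname{Var}^T_{\mu_k^{\rm pl}}(f).$$
The supremum is over centered real functions of $\sigma_{k+1}$ with $|f|\le2$. Put $D_n=0$.

**Theorem 3.1.** *There are constants $\rho<1$ and $\Lambda,C$ such that, for $k_0\le k<n$ and polynomially bounded $T\ge1$,*
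$$D_k(\Lambda T)\le\rho D_{k+1}(T)+C/T+\mathrm{negl},$$
$$D_k^*(\Lambda T)\le CD_{k+1}(T)+C/T+\mathrm{negl}.$$
*Only the negligible terms depend on the polynomial bounding $T$.*

For the rest of the section, fix $k$ and write $D=D_{k+1}(T)$. Fix a small constant $\varepsilon\in(0,1/2)$. The constants $C$ below do not depend on $\varepsilon$.

### 3.1 Removing a site

Let $i=k+1$. Let $\mathcal F$ consist of the first $k$ planted worldlines and the entries of $W$ not involving $i$. Let $\mu^\circ$ be the law of $(\sigma_j^*)_{j\ne i}$ given $\mathcal F$. In this section, $s$ is the worldline at $i$, $\sigma$ lists the other worldlines, and $z\in\mathbb R^{n-1}$ is row $i$ of $W$. Define
$$x=\frac J{\sqrt N}\big(\langle s,\sigma_j\rangle\big)_{j\ne i},\qquad L=e^{x\cdot z-|x|^2/2}.$$
Note that $|x|\le C$.

Let $\gamma$ be standard Gaussian measure. The expectation $\mathbf E$ first draws $\mathcal F$, and then draws $\sigma\sim\mu^\circ$, $s\sim\pi$ and $z\sim\gamma$ independently. The planted law of $(\mathcal F,\sigma,s,z)$ has density $L$ with respect to $\mathbf E$. Put
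$$Z=\mu^\circ(L),\qquad w=\pi(L),\qquad\bar Z=\mu^\circ(w)=\pi(Z).$$
Then
$$\mu^{\rm pl}_{k+1}=L\mu^\circ/Z,\qquad\mu_k^{\rm pl}=L\,(\pi\otimes\mu^\circ)/\bar Z.$$
Since $\pi$ has mean zero, Jensen's inequality gives $w\ge c$.

Let $m^\circ$ be the mean of $\mu^\circ$, let $\bar x=\mu^\circ(x)$, and set $\widetilde Z=e^{\bar x\cdot z-|\bar x|^2/2}$. All moments in $z$ of $L^{\pm1}$, $Z^{\pm1}$ and $\widetilde Z^{\pm1}$ are bounded, uniformly in the other variables. The next lemma will show that $Z\approx\widetilde Z$.

**Lemma 3.2.** *Let $\mu$ be a random probability measure and $y(\sigma)$ a random vector-valued map with $|y|^2\le CN^{1/20}$. Suppose that two independent samples from $\mu$ satisfy $|y(\sigma^1)\cdot y(\sigma^2)|\le CN^{-1/20}$, except with probability $e^{-N^{1/4}}$. If $z$ is an independent standard Gaussian vector, then $\mu(e^{y\cdot z-|y|^2/2})\in[e^{-\varepsilon},e^\varepsilon]$ with overwhelming probability.*

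*Proof.* For fixed vectors $y^1,\dots,y^{2p}$, inclusion–exclusion gives
$$\mathbb E\prod_{u=1}^{2p}\big(e^{y^u\cdot z-|y^u|^2/2}-1\big)=\sum_{\mathsf G}\prod_{\{u,v\}\in\mathsf G}\big(e^{y^u\cdot y^v}-1\big).$$
The sum is over graphs on $2p$ vertices with no isolated vertex. Each has at least $p$ edges. So the $2p$th moment of $\mu(e^{y\cdot z-|y|^2/2})-1$ is $O_p(N^{-p/20})$, for every $p$. ∎

Apply Lemma 2.3 to $\mu^\circ$. The kernels $R(\sigma^1,m^\circ)$, $R(m^\circ,\sigma^2)$ and $R(m^\circ,m^\circ)$ are conditional expectations of $R(\sigma^1,\sigma^2)$. By Markov's inequality, all four are within $2N^{-1/10}$ of $Q$, except with probability $e^{-N^{1/4}}$. Hence $y=x-\bar x$ satisfies the hypotheses of Lemma 3.2. Moreover,
$$Z/\widetilde Z=\mu^\circ\big(e^{y\cdot(z-\bar x)-|y|^2/2}\big),$$
and $z-\bar x$ is standard Gaussian under $\widetilde Z\gamma$. Returning to $\gamma$ by Cauchy–Schwarz, we find that with overwhelming probability under $\mathbf E$,
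$$e^{-\varepsilon}\le Z/\widetilde Z\le e^\varepsilon,\qquad\|R(m^\circ,m^\circ)-Q\|\le2N^{-1/10}.\tag{3.2}$$
In particular, we may *switch* a factor $Z$ to $\widetilde Z$, or back, in the expectation of a nonnegative quantity with bounded moments. Each switch costs a factor $e^\varepsilon$ and a negligible term.

### 3.2 The resolvent channel

Let $S=T/\varepsilon^3$ and
$$P=(1+S\mathcal L_{\mu^\circ})^{-1/2}.$$
This is the average of $e^{-tS\mathcal L_{\mu^\circ}}$ over a Gamma$(1/2)$ time $t$. It is therefore a Markov operator in $\sigma$, reversible for $\mu^\circ$, and it does not depend on $(s,z)$. It has a bounded inverse, and
$$\mu^\circ(|P^{-1}g|^2)=\mu^\circ(|g|^2)+S\mathcal E_{\mu^\circ}(g).\tag{3.3}$$
Write $\mathcal L'$ and $E_l'$ for the generator and conditional expectations of $\mu_{k+1}^{\rm pl}$.

**Lemma 3.3.** *(a) If $0\le\omega\le M$, then*
$$\mu^\circ\big(|P^{-1}g|^2P\omega\big)\le\mu^\circ(\omega|g|^2)+MS\mathcal E_{\mu^\circ}(g).$$
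*(b) For every $r\in L^2(\mu^\circ)$,*
$$\mu^\circ\big(|P(L\mathcal L'r)|^2\big)\le S^{-1}\sum_l\mu^\circ\big(L^2|r-E_l'r|^2\big).$$

*Proof.* The function $P|P^{-1}g|^2-|g|^2$ is nonnegative by Jensen's inequality. Its mean is $S\mathcal E_{\mu^\circ}(g)$ by (3.3). Integrating it against $\omega$ proves (a).

For (b), take $\varphi$ of unit norm in $L^2(\mu^\circ)$ and put $g=P\varphi$. Let $E_l^\circ$ be the conditional expectations of $\mu^\circ$. Under $L\mu^\circ$, the function $r-E_l'r$ is orthogonal to everything that does not depend on $\sigma_l$. Hence
$$\mu^\circ\langle\varphi,P(L\mathcal L'r)\rangle=\sum_l\mu^\circ\big\langle g-E_l^\circ g,\ L(r-E_l'r)\big\rangle.$$
Apply Cauchy–Schwarz and use $S\mathcal E_{\mu^\circ}(g)\le1$, which follows from (3.3). ∎

### 3.3 From slow variance to information

For $j\ne i$, define
$$r_j=(1+T\mathcal L')^{-1}\big(\sigma_j-\mu_{k+1}^{\rm pl}(\sigma_j)\big),\qquad\hat r=\frac J{\sqrt N}\big(\langle s,r_j\rangle\big)_{j\ne i},$$
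$$\mathsf e=\frac1N\sum_j\Big(|r_j|^2+T\sum_l|r_j-E_l'r_j|^2\Big).$$
We have $|r_j|\le2\sqrt\beta$ and $\mathsf e\le CNT$. At most $N$ sites are unpinned, and they are exchangeable. So (3.1) gives $\mathbf E[L\mathsf e]\le D$.

We need this bound with additional weights. The $k_0$ sites that are always pinned are there to supply it.

**Lemma 3.4.** *We have*
$$\mathbf E[L|\hat r|^2]\le J^2(\chi+\varepsilon)D+\mathrm{negl},\qquad\mathbf E[(1+Z^{-1})L^2\mathsf e]\le CD+\mathrm{negl}.$$

*Proof.* Use one factor $L$ to pass to the planted law. That law is invariant under permutations of the $k+1$ pinned sites, and so are $r_j(\sigma^*)$ and $\mathsf e(\sigma^*)$. A weight attached to site $i$ can thus be replaced by the average of the corresponding weights over sites $u\le k_0$.

In the first bound the weight is $s\otimes s$. Its average $k_0^{-1}\sum_u\sigma_u^*\otimes\sigma_u^*$ is within $\varepsilon$ of $G$ with overwhelming probability, and $G\preceq\chi$.

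In the second bound, since $Z^{-1}=\mu_{k+1}^{\rm pl}(L^{-1})$, the weight satisfies
$$(1+Z^{-1})L\le L+L^2+\mu_{k+1}^{\rm pl}(L^{-2}).$$
The analogue of $L$ at site $u$, evaluated at $\sigma^*$, is
$$L_u=\exp\sum_{j\ne u}\big(x_{uj}W^0_{uj}+x_{uj}^2/2\big),\qquad x_{uj}=\frac J{\sqrt N}\langle\sigma_u^*,\sigma_j^*\rangle .$$
With overwhelming probability, the terms with $j\le k_0$ contribute at most $1$ in absolute value to each exponent. Given $\sigma^*$, the remaining factors are independent over $u$ and have bounded moments of all orders. Hence $k_0^{-1}\sum_u(L_u+L_u^2+L_u^{-2})\le C$ with overwhelming probability, and its excess over $C$ has negligible expectation. The same is true after taking conditional expectation given the data, which handles the term $\mu_{k+1}^{\rm pl}(L_u^{-2})$. Since $\mathsf e\le CNT$, the claim follows. ∎

Define the likelihood ratio $F=PL/Z$. It has bounded moments, and $|\nabla_zF|\le CF$.

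**Lemma 3.5.** *(a) $\mathbf E[(Z+Z^2)(F-1)^2]\le CD+\mathrm{negl}$.*

*(b) Let $\delta\in(0,1/2)$ be a constant. If an event $\mathcal B$ has $\gamma(\mathcal B)\le\delta$ for every value of $(\mathcal F,\sigma,s)$, then*
$$\mathbf E[Z^2(F-1)^2;\mathcal B]\le CD/\log(1/\delta)+\mathrm{negl}.$$

*(c) $\mathbf E[ZF\log F]\le(\frac12J^2\chi+C\varepsilon)D+\mathrm{negl}$.*

*Proof.* Since $P$ does not depend on $z$,
$$Z\nabla_zF=P\big[L\,(x-\mu_{k+1}^{\rm pl}(x))\big]=P(L\hat r)+Y,\qquad Y=T\,P(L\mathcal L'\hat r).$$
Lemmas 3.3(b) and 3.4, together with $|P(L\hat r)|^2\le P(L^2|\hat r|^2)$, give
$$\mathbf E[(1+Z^{-1})|Y|^2]\le C\varepsilon^3D+\mathrm{negl},\qquad\mathbf E[(Z+Z^2)|\nabla_zF|^2]\le CD+\mathrm{negl}.\tag{3.4}$$

Fix all variables but $z$. For $q\in\{1,2\}$, the measure $\widetilde Z^q\gamma$ is a multiple of $\gamma_q=\mathcal N(q\bar x,I)$ by a factor in $[1,C]$. The probability measure $Z\gamma$ has a density of bounded $L^2(\gamma_q)$ norm, and $F$ has mean exactly $1$ under $Z\gamma$. So Cauchy–Schwarz gives $|\gamma_q(F)-1|^2\le C\operatorname{Var}_{\gamma_q}(F)$. The Gaussian Poincaré and log-Sobolev inequalities now give
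$$\gamma_q\big((F-1)^2\big)+\operatorname{Ent}_{\gamma_q}\big((F-1)^2\big)\le C\gamma_q(|\nabla_zF|^2).$$
Switching and (3.4) prove (a).

For (b), Cauchy–Schwarz gives $\gamma_2(\mathcal B)\le C\sqrt\delta$. Take $\lambda=\frac12\log(1/\delta)$ and $\varphi=(F-1)^2$ in the entropy inequality
$$\lambda\gamma_2(\varphi;\mathcal B)\le\operatorname{Ent}_{\gamma_2}(\varphi)+\gamma_2(\varphi)\log\gamma_2(e^{\lambda\mathbf 1_{\mathcal B}}).$$
The logarithm is bounded, and we conclude as before.

For (c), recall that $\operatorname{Ent}(F)$ is the minimum over $t>0$ of the mean of the nonnegative function $F\log(F/t)-F+t$. Use this under $Z\gamma$ with $t=\gamma_1(F)\in[1/C,C]$. Switch, apply the log-Sobolev inequality for $\gamma_1$, and switch back. The result is
$$\mathbf E[ZF\log F]\le\frac{e^{2\varepsilon}}2\,\mathbf E\frac{|Z\nabla_zF|^2}{PL}+\mathrm{negl}.$$
Where $F\ge\varepsilon$, Cauchy–Schwarz for $P$ bounds the last integrand by
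$$(1+\varepsilon)P(L|\hat r|^2)+\frac{2|Y|^2}{\varepsilon^2Z}.$$
Where $F<\varepsilon$, it is at most $CZF\le C\varepsilon Z(F-1)^2$. Lemma 3.4, (3.4) and part (a) finish the proof. ∎

### 3.4 From information to slow variance

Let $p=Z\pi/\bar Z$ be the law of $s$ under $\mu_k^{\rm pl}$. Let $p_\sigma=(PL)\pi/Pw$ be its law given that the channel $P$ outputs $\sigma$. Write $\alpha=p_\sigma(s)-p(s)$ for the difference of their means.

**Lemma 3.6.** $\mathbf E[Pw\,|\alpha|^2]\le(J^2\chi^2+C\varepsilon)D+\mathrm{negl}$.

*Proof.* As a measure in $s$, $\widetilde Z\pi$ is proportional to $\nu_{J^2(G-R(m^\circ,m^\circ)),h}$, where $h=JN^{-1/2}\sum_jz_jm_j^\circ$. Let $Z'$ be $Z$ clipped to the interval $[e^{-\varepsilon}\widetilde Z,e^\varepsilon\widetilde Z]$, and let $p'\propto Z'\pi$. By (3.2), $\mathbf E[\bar Z\,d_{\rm TV}(p,p')]$ is negligible.

On the second event in (3.2), each linear tilt of $p'$ has density at most $e^{3\varepsilon}$ with respect to the same tilt of $\nu_{J^2(G-Q),h}$. Since $0\le G-Q\le G$, Lemma 2.1(a) bounds its covariance by $\chi'=e^{3\varepsilon}\chi$. Hence $p'$ is $\chi'$-sub-Gaussian.

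Apply the entropy inequality to the function $\langle\alpha/\chi',s-p(s)\rangle$. This function is bounded, so replacing $p$ by $p'$ in its centered exponential moment costs $O(d_{\rm TV}(p,p'))$. We obtain
$$|\alpha|^2\le2\chi'\operatorname{KL}(p_\sigma\|p)+C\,d_{\rm TV}(p,p').$$
Finally,
$$\mathbf E[Pw\operatorname{KL}(p_\sigma\|p)]=\mathbf E[ZF\log F]-\mathbf E[Pw\log(Pw/\bar Z)].$$
The subtracted term is nonnegative by Jensen's inequality, because $\mu^\circ(Pw)=\bar Z$. Now use Lemma 3.5(c). ∎

**Lemma 3.7.** *Suppose $|z|^2\le4N$ and $M\ge1$. Let $f(s)$ be centered under $p$ with $|f|\le C$, and put $A=\pi(f\,PL)$. Then, for a constant $C_1$,*
$$\bar Z\operatorname{Var}^{C_1MS}_{\mu_k^{\rm pl}}(f)\le\mu^\circ\left(\frac{|A|^2}{P(w\wedge M)}\right)+\frac{C\bar Z}S .$$

*Proof.* Let $\hat\mu=\bar Z\mu_k^{\rm pl}$, and let $\kappa=L\pi/w$ be the conditional law of $s$ given $\sigma$. For a test function $g(s,\sigma)$, put $\bar g=\kappa(g)$. We first show that
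$$\mathcal E_{\mu^\circ}(\bar g)\le C\mathcal E_{\hat\mu}(g).\tag{3.5}$$

For $l\ne i$, define $\kappa^l$ like $\kappa$ but with $x_l$ set to zero. Then $d\kappa^l/d\kappa=1+O(\delta_l)$, where $\delta_l=(1+|z_l|)/\sqrt N$ and $\sum_l\delta_l^2\le C$. Let $g_l$ be the conditional expectation of $g$ under $\hat\mu$ given everything but $\sigma_l$. The function $\kappa^l(g_l)$ does not depend on $\sigma_l$, and
$$\kappa^l(g_l)-\bar g=\kappa^l(g_l-g)+(\kappa^l-\kappa)(g-\bar g).$$
Its squared norm is therefore at most $C\kappa(|g-g_l|^2)+C\delta_l^2\kappa(|g-\bar g|^2)$. Integrate against $w\mu^\circ\ge c\mu^\circ$ and sum over $l$ to get (3.5).

By reversibility, $\hat\mu\langle f,\bar g\rangle=\mu^\circ\langle A,P^{-1}\bar g\rangle$. Lemma 3.3(a) with $\omega=w\wedge M$ gives
$$2\hat\mu\langle f,\bar g\rangle\le\mu^\circ\left(\frac{|A|^2}{P(w\wedge M)}\right)+\hat\mu(|g|^2)+MS\mathcal E_{\mu^\circ}(\bar g).$$
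Also $2\hat\mu\langle f,g-\bar g\rangle\le C\bar Z/S+S\mathcal E_{\hat\mu}(g)$. Add these two bounds and use (3.5) and (3.1). ∎

*Proof of Theorem 3.1.* The planted law of $(\mathcal F,z)$ has density $\bar Z$ under $\mathbf E$, and $|z|^2>4N$ has negligible probability. By Lemma 3.7, it suffices to bound $\mathbf E[|A|^2/P(w\wedge M)]$.

Since $f$ is centered, $A=\pi(fZ(F-1))$. Hence
$$|A|^2\le C\pi\big(Z^2(F-1)^2\big).$$
As $w\wedge M\ge c$, Lemma 3.5(a) gives the bound on $D_k^*$.

For $f=s-p(s)$ we have $A=Pw\cdot\alpha$. Let $\mathcal B=\{P(w\wedge M)<e^{-\varepsilon}Pw\}$. On $\mathcal B$ we have $P(w-M)_+\ge c\varepsilon$, while $\gamma((w-M)_+)\le C/M$ for every $\sigma$. So $\gamma(\mathcal B)\le C/(\varepsilon M)$. Choose the constant $M$ to make this at most $e^{-1/\varepsilon}$. Lemmas 3.6 and 3.5(b) then give
$$\mathbf E\frac{|A|^2}{P(w\wedge M)}\le e^\varepsilon\mathbf E[Pw|\alpha|^2]+C\mathbf E[Z^2(F-1)^2;\mathcal B]\le(J^2\chi^2+C\varepsilon)D+\mathrm{negl}.$$
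Since $\bar J\chi(\bar J)<1$, the coefficient is at most some $\rho<1$ once $\varepsilon$ is small. Take $\Lambda=C_1M/\varepsilon^3$. ∎

## 4 A weak Poincaré inequality for the planted model

We now prove Theorem 2.2. Start Theorem 3.1 at $T=N^{3a+6}$, where $\max_kD_k(T)\le\beta$, and iterate it $O(\log N)$ times. For some constant $b$, and $T=N^b$, we obtain
$$\max_{k_0\le k<n}D_k^*(T)\le N^{-3a-5}.\tag{4.1}$$

Identify the $N$-site planted model with the last $N$ sites of the $n$-site model. In this section $W$ denotes the corresponding $N\times N$ block. The first $k_0$ worldlines and their rows are side information. Let $g$ be a function of the last $N$ worldlines, possibly depending on $W$, with $|g|\le1$.

### 4.1 Revealing the worldlines

Let $f_k(\sigma_{k+1})=\mu_k^{\rm pl}(g\mid\sigma_{k+1})-\mu_k^{\rm pl}(g)$. Testing (3.1) with $tg$, where $t>0$, gives
$$\mu_k^{\rm pl}(f_k^2)=\mu_k^{\rm pl}(f_kg)\le\frac1{2t}\operatorname{Var}^T_{\mu_k^{\rm pl}}(f_k)+\frac t2\big(1+T\mathcal E_{\mu_k^{\rm pl}}(g)\big).$$
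Take expectations given $W$ and sum over $k_0\le k<n$. The $f_k$ are martingale differences, so the left side becomes $\mathbb E[\operatorname{Var}_{\mu_{k_0}^{\rm pl}}(g)\mid W]$. On the right, concavity gives $\mathbb E[\mathcal E_{\mu_k^{\rm pl}}(g)\mid W]\le\mathcal E_{\mu^{\rm pl}}(g)$.

Set $t=N^{-a-2}$, and apply Markov's inequality to (4.1). With probability at least $1-N^{-a-1}$, simultaneously for all $g$,
$$\mathbb E\big[\operatorname{Var}_{\mu_{k_0}^{\rm pl}}(g)\,\big|\,W\big]\le T\mathcal E_{\mu^{\rm pl}}(g)+2N^{-a-1}.\tag{4.2}$$

### 4.2 Removing the side information

Let $z$ list the matrix entries joining the first $k_0$ sites to the others. Put
$$y(\sigma)=\frac J{\sqrt N}\big(\langle\sigma_u^*,\sigma_j\rangle\big)_{u\le k_0<j},\qquad L=e^{y\cdot z-|y|^2/2}.$$
Then $\mu_{k_0}^{\rm pl}\propto L\mu^{\rm pl}$ and $|y(\sigma^1)\cdot y(\sigma^2)|\le Ck_0\|R(\sigma^1,\sigma^2)\|$. Lemma 2.3 with $k=0$ shows that Lemma 3.2 applies.

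Let $\mathbf E'$ average over the first $k_0$ worldlines and over $z\sim\gamma$, with $W$ fixed. For $g_0=g-\mu^{\rm pl}(g)$,
$$\mathbb E\big[\mu_{k_0}^{\rm pl}(g_0)^2\,\big|\,W\big]=\mathbf E'\frac{\mu^{\rm pl}(g_0L)^2}{\mu^{\rm pl}(L)}\le2\mathbf E'\mu^{\rm pl}(g_0L)^2+2\mathbf E'\mathbf 1\{\mu^{\rm pl}(L)<1/2\}.$$
By Lemma 3.2, the last term is at most $N^{-a-1}$ with overwhelming probability over $W$. Integrating out $z$ and using $\mu^{\rm pl}(g_0)=0$,
$$\mathbf E'\mu^{\rm pl}(g_0L)^2=\mathbf E'(\mu^{\rm pl})^{\otimes2}\Big(g_0(\sigma^1)g_0(\sigma^2)\big(e^{y(\sigma^1)\cdot y(\sigma^2)}-1\big)\Big).$$
By Lemma 2.3, the last factor has $L^2$ norm at most $1/4$ with overwhelming probability over $W$. Cauchy–Schwarz then bounds this expression by $\frac14\operatorname{Var}_{\mu^{\rm pl}}(g)$.

The law of total variance and (4.2) now give
$$\operatorname{Var}_{\mu^{\rm pl}}(g)\le2T\mathcal E_{\mu^{\rm pl}}(g)+6N^{-a-1}.$$
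This proves Theorem 2.2. ∎

## 5 Concentration of the self-overlap

This section proves Proposition 1.3. We fix $J\in(0,J_c)$ and deal with uniformity at the end.

Let $\Pi$ average a function over each of $d$ equal subintervals of $[0,\beta)$, and let $\mathcal H_d$ be its range. For $h\in\mathcal H_d$ and a symmetric operator $K$ on $\mathcal H_d$, put
$$\psi(h;K)=\log\nu\big(e^{\frac12\langle s,Ks\rangle+\langle h,s\rangle}\big),\qquad\text{so that}\qquad\nabla^2\psi=\Pi\operatorname{Cov}_{K,h}\Pi.$$
Let $\bar G=G+\eta$, where the constant $\eta>0$ is so small that the row sum $\bar\chi$ of $\operatorname{Cov}_{J^2\bar G,0}$ satisfies $J\bar\chi<1$. By Lemma 2.1(c), $\operatorname{Cov}_{J^2\bar G,0}\le G+J^2\bar\chi^2\eta$. Take $d$ large enough that $\|\Pi G\Pi-G\|_\infty\le(1-J^2\bar\chi^2)\eta$. Lemma 2.1(a) then shows that, for every $h$,
$$0\le V\le\bar G\quad\Longrightarrow\quad0\le\nabla^2\psi(h;J^2V)\le\bar G\ \text{ and }\ \nabla^2\psi(h;J^2V)\preceq\bar\chi.\tag{5.1}$$

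We also use the following fact. If $0\preceq\nabla^2\Phi\preceq v$ everywhere, then $|\nabla\Phi(h)-\nabla\Phi(h')|^2\le v\langle\nabla\Phi(h)-\nabla\Phi(h'),h-h'\rangle$. Taking independent copies of a random $h$ gives
$$\operatorname{Tr}\operatorname{Cov}(\nabla\Phi(h))\le v\operatorname{Tr}\operatorname{Cov}(\nabla\Phi(h),h).\tag{5.2}$$

### 5.1 Stable solutions are ferromagnetic

A competing self-overlap need not be nonnegative or translation invariant, so correlation inequalities do not apply to it directly. The next lemma overcomes this.

**Lemma 5.1.** *Let $h\in\mathcal H_d$ be random. If $V=\mathbb E\nabla^2\psi(h;J^2V)$ and $J\|V\|_{\rm op}\le1$, then $0\le V\le\bar G$.*

*Proof.* Given $h$, draw $s\sim\nu_{J^2V,h}$. Starting from $V_0=0$, we construct kernels with $0\le V_l\le\bar G$ and $\delta_l:=V-V_l\succeq0$.

Observe $\varphi=J^2\delta_l\Pi s+J\zeta$, where $\zeta\sim\mathcal N(0,\delta_l)$ is independent noise. The posterior of $s$ is $\nu_{J^2V_l,h+\varphi}$. Define
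$$V_{l+1}=\mathbb E\nabla^2\psi(h+\varphi;J^2V_l).$$
By (5.1), $0\le V_{l+1}\le\bar G$. Let $m=\nabla\psi(h+\varphi;J^2V_l)$ be the posterior mean of $\Pi s$. The law of total covariance gives $\delta_{l+1}=\mathbb E\operatorname{Cov}(m\mid h)\succeq0$.

We have $\operatorname{Cov}(m,\varphi\mid h)=\operatorname{Cov}(\Pi s,\varphi\mid h)$. So (5.1) and (5.2) give
$$\operatorname{Tr}\delta_{l+1}\le\bar\chi J^2\operatorname{Tr}(V\delta_l)\le J\bar\chi\operatorname{Tr}\delta_l.$$
Hence $V_l\to V$. ∎

### 5.2 Critical points of the Parisi formula

We recall the Parisi functional for the vector spin $\Pi s$. Fix $\ell\ge2$ and a symmetric operator $K$ on $\mathcal H_d$. Take $0=Q_{-1}\preceq Q_0\preceq\dots\preceq Q_{\ell-1}$, and write $\Delta_j=Q_j-Q_{j-1}$ and $x_j=j/\ell$. Define
$$\Phi_{\ell-1}(h)=\psi(h;K-J^2Q_{\ell-1}),\qquad\Phi_{j-1}(h)=\frac1{x_j}\log\mathbb Ee^{x_j\Phi_j(h+J\zeta_j)},$$
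where $\zeta_j\sim\mathcal N(0,\Delta_j)$. The case $x_0=0$ is read as an ordinary expectation. Set
$$\mathcal P_\ell(Q,K)=\Phi_{-1}(0)+\frac{J^2}{4\ell}\sum_j\|Q_j\|^2 .$$

**Theorem 5.2** ([Che23, equation (1.3) and Proposition 2.3], building on [Pan18]). *The limit*
$$\mathcal P(K)=\lim_{N\to\infty}\frac1N\mathbb E\log\int\exp\Big(JU(\Pi\sigma)-\frac{NJ^2}4\|R(\Pi\sigma)\|^2+\frac N2\langle K,R(\Pi\sigma)\rangle\Big)\nu^{\otimes N}(d\sigma)$$
*exists, and is convex and differentiable in $K$. It equals both $\inf_{\ell,Q}\mathcal P_\ell(Q,K)$ and $\lim_{\ell\to\infty}\min_Q\mathcal P_\ell(Q,K)$.*

The cited formula is an infimum over all increasing paths. We have restricted to step paths, which is allowed by the $L^1$ continuity of the functional, and written the functional in its usual recursive form; see [MW24, Section 1]. The diagonal couplings included in [Che23] do not affect the limit.

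Define $\Theta(V)=\mathcal P(J^2V)-\frac{J^2}4\|V\|^2$.

**Lemma 5.3.** *Every critical point $V_*$ of $\Theta$ satisfies*
$$\|V_*-G\|_\infty\le\frac{\|\Pi G\Pi-G\|_\infty}{1-J^2\bar\chi^2}.$$

*Proof.* Let $K=J^2V_*$, so that $2\nabla\mathcal P(K)=V_*$. For each $\ell$, let $Q$ minimize the coercive function $\mathcal P_\ell(\cdot,K)$. Constants in this proof do not depend on $\ell$.

Let $h_{-1}=0,h_0,\dots,h_{\ell-1}$ be the Markov chain whose $j$th step is $\mathcal N(h_{j-1},J^2\Delta_j)$ tilted by $e^{x_j\Phi_j}$. Put $m_j=\nabla\Phi_j(h_j)$, $B_j=\nabla^2\Phi_j(h_j)$ and $M_j=\mathbb E\,m_j\otimes m_j$. Differentiating the recursion shows that $m_j$ is a martingale, and $m_{-1}=0$ by symmetry. A second differentiation and Gaussian integration by parts give
$$B_{j-1}=\mathbb E[B_j\mid h_{j-1}]+x_j\operatorname{Cov}(m_j\mid h_{j-1}),\qquad\operatorname{Cov}(h_j,m_j\mid h_{j-1})=J^2\Delta_jB_{j-1}.\tag{5.3}$$
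Also $|\nabla\Phi_j|^2\le\beta$ and $0\preceq\nabla^2\Phi_j\preceq\beta$.

*Step 1: first-order conditions.* The derivative of $\Phi_{-1}(0)$ in the covariance $\Delta_j$ is $\frac{J^2}2(\mathbb EB_j+x_jM_j)$. Its derivative through the interaction $K-J^2Q_{\ell-1}$, with respect to $Q_{\ell-1}$, is $-\frac{J^2}2(\mathbb EB_{\ell-1}+M_{\ell-1})$. Together with (5.3), these give
$$\nabla_{Q_j}\mathcal P_\ell=\frac{J^2}{2\ell}(Q_j-M_j).\tag{5.4}$$
The sequence $(M_j)$ is admissible. Moving $Q$ toward it would lower $\mathcal P_\ell$ unless $Q_j=M_j$ for all $j$.

*Step 2: second-order conditions.* Let $j\ge0$, and let $v$ be a unit vector in the range of $\Delta_{j+1}$. If $j=\ell-1$, let $v$ be any unit vector. We claim that
$$J\,\mathbb E\langle v,B_jv\rangle\le1+O(1/\ell).\tag{5.5}$$

Replacing $Q_j$ by $Q_j+t\,v\otimes v$ is admissible for small $t>0$. Let $\Phi_j^t$ be the new function at level $j$. For a standard Gaussian $\zeta$, define
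$$\Phi^{[x]}(h)=x^{-1}\log\mathbb Ee^{x\Phi_j^t(h+J\sqrt t\,\zeta v)} .$$
Then $\Phi_j=\Phi^{[x_{j+1}]}$, where $x_\ell=1$. Up to level $j$, the new chain can be generated by using the old covariances with terminal function $\Phi^{[x_j]}$, and then taking one more tilted step in direction $v$.

The $x$-derivatives of $\Phi^{[x]}$ and $\nabla\Phi^{[x]}$ are $O(t)$, since they are controlled by covariances of $O(\sqrt t)$-Lipschitz functions of $\zeta$. So the terminal function and its gradient change by $O(t/\ell)$ in supremum norm. All earlier functions $\Phi_i$ then change by $O(t/\ell)$ too. So does the log-density of the chain relative to the untilted walk, which is $x_j\Phi_j(h_j)-\ell^{-1}\sum_{0\le i<j}\Phi_i(h_i)$.

The extra step contributes the conditional variance of the martingale. Therefore, as $t\downarrow0$,
$$\langle v,M_j^tv\rangle=\langle v,M_jv\rangle+tJ^2\mathbb E\langle v,B_jv\rangle^2+O(t/\ell)+o(t).$$
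Minimality and (5.4) force $J^2\mathbb E\langle v,B_jv\rangle^2\le1+O(1/\ell)$. Jensen's inequality gives (5.5).

*Step 3: the last level is ferromagnetic.* The function $\mathcal P_\ell(Q,\cdot)$ has bounded second derivatives. It lies above the convex function $\mathcal P$, and exceeds it by $o(1)$ at $K$ as $\ell\to\infty$. Its gradient at $K$ therefore converges to $\nabla\mathcal P(K)$. By Step 1, this says
$$\mathbb EB_{\ell-1}+Q_{\ell-1}=V_*+o(1).\tag{5.6}$$

The $j$th increment of the chain has conditional mean and conditional variance at most $C\operatorname{Tr}\Delta_j$. Since $\sum_j\operatorname{Tr}\Delta_j\le\beta$, the laws of $h_{\ell-1}$ are tight. Pass to a subsequence along which $h_{\ell-1}\to h$ in law and $\mathbb EB_{\ell-1}\to V$. By (5.6), $K-J^2Q_{\ell-1}\to J^2V$, so $V=\mathbb E\nabla^2\psi(h;J^2V)$. By (5.5), $J\|V\|_{\rm op}\le1$.

Lemma 5.1 gives $0\le V\le\bar G$. Since spins are bounded, (5.1) now implies $\nabla^2\Phi_{\ell-1}\preceq\bar\chi+o(1)$, uniformly in the field.

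*Step 4: the minimizer is trivial.* Suppose some $\Delta_j$ is nonzero, and take the largest such $j$. Then $\Phi_j=\Phi_{\ell-1}$. Step 1, (5.2) and (5.3) give
$$\operatorname{Tr}\Delta_j=\mathbb E\operatorname{Tr}\operatorname{Cov}(m_j\mid h_{j-1})\le(\bar\chi+o(1))J^2\operatorname{Tr}(\Delta_j\mathbb EB_{j-1})\le(J\bar\chi+o(1))\operatorname{Tr}\Delta_j .$$
The last inequality is (5.5) at level $j-1$ if $j\ge1$. If $j=0$, it is (5.5) at level $\ell-1$, because then $B_{-1}=\mathbb EB_{\ell-1}$. For large $\ell$ this is a contradiction.

Thus $Q=0$, $h=0$, and $V_*=V=\Pi\operatorname{Cov}_{J^2V_*,0}\Pi$ with $0\le V_*\le\bar G$. Lemma 2.1(c) gives $\|V_*-\Pi G\Pi\|_\infty\le J^2\bar\chi^2\|V_*-G\|_\infty$, and the lemma follows. ∎

### 5.3 Proof of Proposition 1.3

Taking $Q=0$ in Theorem 5.2 shows that
$$\Theta(V)\le\Theta_0(V):=\log\nu\big(e^{J^2\langle s,Vs\rangle/2}\big)-\frac{J^2}4\|V\|^2.$$
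The function $\Theta_0$ is defined on all symmetric Hilbert–Schmidt kernels and has bounded third derivative. At $G$ it has value $\Theta_*$ and gradient zero. By Lemma 2.1(b), its Hessian there is at most $-\frac{J^2}2(1-J^2\chi^2)$. So we can fix $r\in(0,\varepsilon/2)$ and $c_1>0$, independent of $d$, with $\Theta_0\le\Theta_*-c_1$ on the sphere $\|V-G\|=r$.

For large $d$, Lemma 5.3 places every critical point of $\Theta$ strictly inside that sphere. Since $\Theta\to-\infty$ at infinity, its maximum over $\{\|V-G\|\ge r\}$ is attained on the sphere. Hence $\Theta\le\Theta_*-c_1$ on this whole set.

Cover the compact set of operators $V$ on $\mathcal H_d$ with $\|V\|\le\beta$ and $\|V-G\|\ge r$ by finitely many balls of radius $\delta$ centered in it. If $R(\Pi\sigma)$ lies in the ball around $V$, then
$$0\le-\frac{J^2}4\|R(\Pi\sigma)\|^2+\frac{J^2}2\langle V,R(\Pi\sigma)\rangle-\frac{J^2}4\|V\|^2+\frac{J^2\delta^2}4 .$$
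Take $\delta$ small. Theorem 5.2 and Gaussian concentration give, with probability $1-e^{-cN}$,
$$\nu^{\otimes N}\big(e^{JU(\Pi\sigma)};\ \|R(\Pi\sigma)-G\|\ge r\big)\le e^{N(\Theta_*-c_1/2)}.$$

We now remove $\Pi$. Suppose $\|W\|_{\rm op}\le3\sqrt N$. For a large constant $C_2$ independent of $d$, configurations with more than $C_2N$ jumps contribute at most $e^{N(\Theta_*-c_1)}$ to $\nu^{\otimes N}(e^{JU})$. All other configurations have $\sum_i|\sigma_i-\Pi\sigma_i|^2\le C_2N\beta/d$. For them,
$$|U(\sigma)-U(\Pi\sigma)|\le CN/d,\qquad\|R(\sigma)-R(\Pi\sigma)\|\le C/\sqrt d.$$
So if $d$ was chosen large enough, configurations with $\|R(\sigma)-G\|>\varepsilon$ contribute at most $e^{N(\Theta_*-c_1/3)}$. By (2.3) and Lemma 2.4(a), the total is at least $e^{N(\Theta_*-c_1/4)}$ with probability $1-e^{-cN}$. This proves the proposition at each fixed $J>0$. At $J=0$ it is Hoeffding's inequality in Hilbert space.

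Finally, $G$ is continuous in $J$, and $d\mu_{J'}/d\mu_J\le e^{C|J-J'|N}$ when $\|W\|_{\rm op}\le3\sqrt N$. The bound at $J$ with $\varepsilon/2$ therefore gives the bound with $\varepsilon$ on a neighborhood of $J$. Compactness of $[0,\bar J]$ completes the proof. ∎

## A Deferred estimates

Both Lemma 2.3 and Lemma 2.4 rest on a dimension-free bound for sums of independent vectors. We prove it by subsampling, in the manner of Maurey's empirical method.

**Lemma A.1.** *Let $\xi_1,\dots,\xi_n$, with $n\le2N$, be independent centered vectors in a Hilbert space with $|\xi_i|\le B$. Suppose that $\sum_i\log\mathbb Ee^{\langle A,\xi_i\rangle}\le Nv|A|^2/2$ whenever $|A|\le r$, where $r\in(0,\infty]$. Then for $\lambda<1/v$, the sum $S=\sum_i\xi_i$ satisfies*
$$\mathbb E\big[e^{\lambda|S|^2/(2N)};\ |S|\le Nvr\big]\le C(B,v,\lambda).$$

*Proof.* Put each index in a set $I$ independently with probability $p$, and let $S_I$ be the partial sum. Given the $\xi_i$, with probability at least $1/2$ we have $|S_I/p-S|\le B'\sqrt N$, where $B'=2B/\sqrt p$. On this event, the unit vector $e$ in the direction of $S_I$ satisfies
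$$\langle e,S-S_I\rangle\ge(1-p)|S|-2B'\sqrt N.$$
Given $I$, the sum $S-S_I$ is independent of $e$. It obeys the assumed exponential moment bound, since each logarithm is nonnegative. So for $u\le vr\sqrt N$, Chernoff's bound gives
$$\Pr[|S|\ge u\sqrt N]\le2\exp\Big(-\frac{((1-p)u-2B')_+^2}{2v}\Big).$$
Choose $p$ with $(1-p)^2>\lambda v$ and integrate. ∎

We will use the following consequence. Fix $\lambda_1$ with $\bar J^2<\lambda_1<\chi(\bar J)^{-2}$, and take $\varepsilon_0$ small. Let $\sigma'$ be a fixed configuration with $\|R(\sigma')-G\|\le\varepsilon_0$. Let the $\sigma_i$ be independent $\chi$-sub-Gaussian worldlines with means $m_i$. Since $\sum_i|A\sigma_i'|^2\le N(\chi+\varepsilon_0)\|A\|^2$, Lemma A.1 applies to $\xi_i=(\sigma_i-m_i)\otimes\sigma_i'$ with $v=\chi(\chi+\varepsilon_0)$ and $r=\infty$. It gives
$$\mathbb E\exp\Big(\frac{\lambda_1N}2\|R(\sigma-m,\sigma')\|^2\Big)\le C.\tag{A.1}$$

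### A.1 Proof of Lemma 2.3

*Step 1: choosing $Q$.* For a trace class operator $Q\succeq0$, the *$Q$-channel* observes $s\sim\pi$ through $h=J^2Qs+J\zeta$, where $\zeta\sim\mathcal N(0,Q)$. The posterior is $\nu_{J^2(G-Q),h}$. Let $\operatorname{mmse}(Q)\preceq G$ be the expected posterior covariance. This map is continuous in trace norm. It is decreasing for $\preceq$, since increasing $Q$ amounts to adding an independent observation.

Put $\theta=k/n$, $V_0=0$ and $V_{l+1}=(1-\theta)\operatorname{mmse}(G-V_l)$. These operators increase for $\preceq$ and are bounded by $G$. They converge in trace norm to a solution of
$$V=(1-\theta)\operatorname{mmse}(G-V).\tag{A.2}$$
By Lemma 2.1(a) and induction, $0\le V_l\le G$, so $0\le V\le G$. If $k=0$, we use the solution $V=G$. Set $Q=G-V$.

*Step 2: interpolation.* For $t\in[0,1]$, multiply the signal in $W$ by $\sqrt t$, and also observe every $\sigma_i^*$ through the $(1-t)Q$-channel. Let $\mathcal H_t(\sigma)$ be the log-likelihood ratio of these observations against pure noise. With the pinned worldlines held at their planted values, define
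$$X(\sigma)=\frac N2\|R(\sigma,\sigma^*)-Q\|^2,\qquad\phi(t,\lambda)=\mathbb E\log\int e^{\mathcal H_t+\lambda X}d\pi^{\otimes(n-k)}.$$
Write $\langle\cdot\rangle_{t,\lambda}$ for the corresponding Gibbs average. Gaussian integration by parts and (2.1) give
$$\partial_t\phi=J^2\mathbb E\langle X\rangle_{t,\lambda}-\frac{NJ^2}4\mathbb E\big\langle\|R(\sigma^1,\sigma^2)-Q\|^2\big\rangle_{t,\lambda}-\kappa,$$
where $\kappa=\frac{J^2}4(N\|Q\|^2+n\beta^2/N)$.

At $\lambda=0$, Bayes' rule shows that $(\sigma^1,\sigma^2)$ and $(\sigma^1,\sigma^*)$ have the same law. Hence $\partial_t\phi(t,0)\ge-\kappa$. For every $\lambda$, we have $\partial_t\phi\le J^2\partial_\lambda\phi-\kappa$. Fix $\lambda_0\in(\bar J^2,\lambda_1)$ and integrate along $\lambda=\lambda_0-tJ^2$. Subtracting the bound at $\lambda=0$ gives
$$\mathbb E\log\big\langle e^{(\lambda_0-J^2)X}\big\rangle_{1,0}\le\mathbb E\log\big\langle e^{\lambda_0X}\big\rangle_{0,0}.\tag{A.3}$$

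*Step 3: the decoupled model.* At $t=0$, the worldlines are conditionally independent, with means $m_i$. They are $\chi$-sub-Gaussian by Lemma 2.1(a). Write
$$R(\sigma,\sigma^*)-Q=R(\sigma-m,\sigma^*)+\big(R(m,\sigma^*)-Q\big).$$
The kernel $R(m,\sigma^*)$ is a normalized sum of independent bounded terms. Its mean is $(n/N)Q$, by (A.2). Hence $N\mathbb E\|R(m,\sigma^*)-Q\|^2\le C$.

The first term is controlled by (A.1), unless $\|R(\sigma^*)-G\|>\varepsilon_0$. That event has probability at most $e^{-cN}$, and $X\le CN$ always. Since $\lambda_0<\lambda_1$, the right side of (A.3) is at most $C$.

*Step 4: concentration.* The logarithm on the left of (A.3) is a difference of two log-partition functions. Each is $C\sqrt N$-Lipschitz in $W^0$.

After averaging over $W^0$, each changes by at most $C$ when one $\sigma_i^*$ is changed. Indeed, the deterministic terms change by $O(1)$. If $i$ is pinned, there is also a Gaussian term from row $i$. It is independent of the other terms and has bounded variance, so deleting it changes the average by $O(1)$.

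Gaussian concentration and McDiarmid's inequality show that the logarithm is at most $N^{3/4}$, except with probability $e^{-c\sqrt N}$. Markov's inequality then gives $\Pr[X>N^{4/5}/2]\le e^{-N^{1/3}}$. Replacing $\sigma^*$ by a second posterior sample finishes the proof. ∎

### A.2 Proof of Lemma 2.4

For (a), let $\mathcal Z_{\mathcal G}\le\mathcal Z$ be the integral defining $\mathcal Z$, restricted to $\mathcal G$. Then $\mathbb E\mathcal Z_{\mathcal G}=\pi^{\otimes N}(\mathcal G)\to1$. Write $R_{12}=R(\sigma^1,\sigma^2)$. By (2.1) and (A.1),
$$\mathbb E\big[\mathcal Z_{\mathcal G}^2+|\nabla_W\mathcal Z_{\mathcal G}|^2\big]\le C\int_{\mathcal G^2}\big(1+N\|R_{12}\|^2\big)e^{NJ^2\|R_{12}\|^2/2}\,d\pi^{\otimes2N}\le C.$$
By the Paley–Zygmund and Markov inequalities, the set
$$\mathcal A=\{W:\mathcal Z_{\mathcal G}\ge1/2,\ |\nabla\log\mathcal Z_{\mathcal G}|\le C\}$$
has probability at least $c$. Since $\log\mathcal Z_{\mathcal G}$ is convex in $W$, it is at least $-\log2-C\operatorname{dist}(W,\mathcal A)$. Gaussian concentration of this distance proves (a).

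For (b), take $\xi_i=\sigma_i\otimes\sigma_i-G$ under $\pi^{\otimes N}$. By Lemma 2.1(b) and Taylor's theorem, the hypothesis of Lemma A.1 holds for any $v>2\chi^2$, with some $r>0$. We have $\Xi=\frac{J^2}2\cdot\frac{|S|^2}{2N}$. Choose $v$ and $c_0$ with $(1+c_0)\bar J^2v/2<1$, and take $\varepsilon_0\le vr$. ∎

### A.3 Proof of (1.1)

The free worldline has susceptibility $\chi(0)=\tanh(\beta\Gamma)/\Gamma$, read as $\beta$ when $\Gamma=0$. The inequalities $\chi(0)\le\chi(J)\le\beta$ give $1/\beta\le J_c\le1/\chi(0)$.

Let $\chi_l$ be the row sum of $G_l$, and let $u(t)$ be the row sum of $\operatorname{Cov}_{tJ^2G_l,0}$. By (2.2), $u'\le J^2\chi_lu^2$. Hence
$$1/\chi_{l+1}\ge1/\chi(0)-J^2\chi_l.$$
If $2J\chi(0)<1$, induction gives $1/\chi_l\ge1/\chi(0)-J>J$ for all $l$. So $J\chi(J)<1$, and $J_c\ge1/(2\chi(0))$. ∎
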